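\documentclass[a4paper,10pt]{article}
\usepackage{amsmath,amssymb}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}
\numberwithin{equation}{section}
\newcommand{\Tr}{\mathrm{Tr}}
\newcommand{\E}{\mathbb{E}}
\newcommand{\R}{\mathbb{R}}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\T}{\mathcal{T}}
\newcommand{\cS}{\mathcal{S}}
\newcommand{\la}{\langle}
\newcommand{\ra}{\rangle}
\newcommand{\proof}{\noindent{\bf Proof} - }
\newcommand{\qed}{\hfill$\square$\par\medskip}

\begin{document}

\title{The Luttinger model with a barrier.\\ Proof of the Kane--Fisher dichotomy.}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\begin{abstract}
Kane and Fisher predicted that a single barrier, however weak, turns a
one-dimensional Fermi gas with repulsive interaction into an insulator, while a
barrier, however strong, becomes transparent if the interaction is attractive. We
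prove both statements for the Luttinger model with a point barrier and any number
of spin components. At low imaginary frequency and low temperature, the Kubo
conductance tends to zero in the first case and to that of the clean wire in the
second. Neither the interaction nor the reflection or transmission probability is
assumed to be small. The Ward identities of the bulk reduce the model to a
Toeplitz determinant in a random phase, which is then controlled by an induction
over frequency scales.
\end{abstract}

\section{Main Results}

\subsection{Introduction}

The conductance of a wire of free fermions containing a defect is proportional to
the transmission probability of the defect. In 1992 Kane and Fisher \cite{KF},
building on \cite{LP,Ma}, argued that any interaction destroys this picture at low
energy. Let $K$ be the Luttinger parameter of the wire, which is smaller than $1$
for repulsive and larger than $1$ for attractive forces. The prediction is that:
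a) if $K<1$, every barrier cuts the wire and the conductance vanishes; b) if $K>1$,
every barrier heals and the conductance is that of the clean wire. The same
threshold appears in the dissipative transition of Schmid and Bulgadaev
\cite{Sc,Bu} and in the Coulomb blockade of a conductor in series with a resistor
\cite{SS}.

The original argument examines the stability of the two extreme cases, the clean
wire and the cut wire, and assumes that the Renormalization Group flow joins them
without meeting another fixed point. This assumption is supported by a leading
logarithm calculation at weak interaction \cite{MYG}, by a free fermion solution
at $K=1/2$ \cite{KF} and by the Bethe ansatz for the boundary sine-Gordon model
\cite{FLS}. It cannot be justified by expanding in the barrier, because a weak
barrier grows if $K<1$ and a weak link grows if $K>1$. Moreover, at $K=1$ every
intermediate transmission is a fixed point. The closest mathematical results we
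know concern the discrete Gaussian chain with $1/r^2$ interaction, a caricature of
the bosonized problem \cite{FZ,Ga}. They describe that chain at sufficiently low
or high temperature and do not locate the threshold. To our knowledge, a) and b)
have not been proved for general $K$ in any model.

Here we prove a) and b) for the Luttinger model \cite{ML} with a point barrier. We
use local gauge invariance, as does the work of Benfatto, Falco and Mastropietro on the
extended Hubbard chain \cite{BFM}, which builds on \cite{BM}. In that work the
marginal terms, which no term by term estimate can control, are handled through
the local gauge invariance of a reference model with linear dispersion and non
local interaction. What is left is then analyzed scale by scale. A barrier breaks
the chiral gauge invariance at one point only, so that the gauge transformation
moves the whole interaction to that point. We use two reference models, the cut
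wire in the repulsive case and the clean wire in the attractive one. With this
choice the interaction becomes, in both cases, a {\it real} random phase, whose
distribution is a positive measure.

Reductions of this kind are familiar in the physical literature \cite{DL,GYL}, and
a determinant of the type we obtain was introduced by Nazarov \cite{Na}. We derive
it in \S\ref{s21}--\S\ref{s22} in the form we need. The main new step is the
analysis of the resulting measure at arbitrary transmission. We express the
conductance through the low frequency part of an operator that carries one unit of
charge under shifts of the phase. We then show that this part vanishes, by
separating scales and applying an inequality of Mermin--Wagner type \cite{Me}.

\subsection{The Model and the Conductance}

We consider $N\ge1$ species of fermions on the line, each with a right moving
component $\psi_+$ and a left moving component $\psi_-$. The one particle
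Hamiltonian $h_j$ of the species $j$ acts as $\mp i\partial_x$ on $\psi_\pm$ for
$x\ne0$, with the boundary condition
\begin{equation}\label{bc}
\begin{pmatrix}\psi_-(0^-)\\ \psi_+(0^+)\end{pmatrix}
=S_j\begin{pmatrix}\psi_+(0^-)\\ \psi_-(0^+)\end{pmatrix},\qquad S_j\in U(2).
\end{equation}
The transmission probability is $\T_j=|(S_j)_{12}|^2$. If $H_0$ is the second
quantization of $\oplus_jh_j$ and $\rho(x)$ is the normal ordered density, summed
over all $2N$ components, the Hamiltonian is
\begin{equation}\label{ham}
H=H_0+\frac12\int dx\,dy\;v(x-y)\rho(x)\rho(y).
\end{equation}
The potential $v$ is a real even Schwartz function. We call it
\begin{enumerate}
\item {\it repulsive}, if $\hat v\ge0$ and $\hat v(0)>0$;
\item {\it attractive}, if $-\pi/N<\hat v\le0$ and $\hat v(0)<0$.
\end{enumerate}
The bound $\hat v>-\pi/N$ is the stability condition of the clean wire. For
$\omega\neq0$ we put
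\begin{equation}\label{K}
K(\omega)=\frac{|\omega|}\pi\int\frac{dp}{\omega^2+p^2(1+N\hat v(p)/\pi)},\qquad
K=\lim_{\omega\to0}K(\omega)=\Big(1+\frac{N\hat v(0)}\pi\Big)^{-1/2}.
\end{equation}

We define the correlations of (\ref{ham}) at inverse temperature $\beta$ by their
functional integral, directly in infinite volume. Let $\mathcal U$ be the space of
smooth functions $u(x,\tau)$ which are $\beta$-periodic in $\tau$ and of Schwartz
class in $x$. The symbol $\la\cdot,\cdot\ra$ denotes the integral of the product
over all variables, with $0\le\tau<\beta$. Let $g_j=(\partial_\tau+h_j)^{-1}$, with
antiperiodic conditions in $\tau$. The Wick rule gives the generating functional of
the free densities:
\begin{equation}\label{Z}
Z[u]=\la{\bf T}e^{\int u\rho}\ra_0=\prod_{j=1}^N
e^{-\frac12\Tr'(g_ju)^2}\,{\det}_3(1-g_ju),\qquad u\in\mathcal U .
\end{equation}
Here $\det_3$ is the regularized determinant \cite{Si}, which sums the loops with
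at least three vertices. It is entire in $u$, since $g_ju$ belongs to every
Schatten class of index larger than $2$. The symbol $\Tr'$ denotes the loop with
two vertices, integrated first over the space variables, as time ordering
prescribes.

The interaction is introduced by the Hubbard--Stratonovich formula. Put $\iota=i$
in the repulsive case and $\iota=1$ in the attractive one, and let $|v|$ be the
operator with symbol $|\hat v(p)|$ on $L^2(dx\,d\tau)$. Choose real functions
$e_1,e_2,\ldots\in\mathcal U$ with dense span, and let $Q_n$ be the orthogonal
projection on the span of $|v|^{1/2}e_1,\ldots,|v|^{1/2}e_n$. Let $\E_n$ be the
expectation over the centered Gaussian field $a\in\mathcal U$ with covariance
$|v|^{1/2}Q_n|v|^{1/2}$. For real $u\in\mathcal U$ we define the generating
functional $\mathcal W$ and the truncated density correlation $\Xi$ by
\begin{equation}\label{W}
e^{\mathcal W(u)}=\lim_{n\to\infty}\frac{\E_nZ[\iota(a+u)]}{\E_nZ[\iota a]},\qquad
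\la u,\Xi u\ra=\iota^2\,\partial_\varepsilon^2\,\mathcal W(\varepsilon u)\Big|_{\varepsilon=0}.
\end{equation}

The conductance is the response to a voltage drop $V_0(x)=\frac12{\rm sgn}(x)$ at
the barrier. We approximate $V_0$ by Schwartz functions $V_\delta$ with
$\hat V_\delta(p)=\eta_\delta(p)/(ip)$, where $\eta_\delta$ is even,
$0\le\eta_\delta\le1$ and $\eta_\delta(p)\to1$ as $\delta\to0$ for $p\ne0$. For a
Matsubara frequency $\omega\in\frac{2\pi}\beta\Z$, $\omega>0$, the {\it Kubo
conductance} in units of $e^2/h$ is
\begin{equation}\label{G}
G_\beta(\omega)=\frac{4\pi\omega}\beta\lim_{\delta\to0}\la u_\delta,\Xi u_\delta\ra,
\qquad u_\delta(x,\tau)=V_\delta(x)\cos\omega\tau .
\end{equation}
This is the imaginary frequency Kubo formula used in \cite{KF}, written in terms
of the charge transferred through the barrier.

\subsection{The non interacting case}

If $v=0$ and all $\T_j=1$, the density correlation is the Fourier multiplier
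\begin{equation}\label{Pi1}
\Pi_1(p,\omega)=\frac N\pi\,\frac{p^2}{\omega^2+p^2}.
\end{equation}
A barrier modifies it by a term of rank one at each frequency. Write
$u=\sum_\omega u_\omega(x)e^{i\omega\tau}$ and define a function of $\tau$ with
zero mean by
\begin{equation}\label{ell}
(\ell u)(\tau)=\sum_{\omega\ne0}e^{i\omega\tau}\int dx\;\ell_\omega(x)u_\omega(x),
\qquad\ell_\omega(x)=|\omega|\,{\rm sgn}(x)\,e^{-|\omega x|}.
\end{equation}
We write $\partial=\partial_\tau$ and $|\partial|=(-\partial^2)^{1/2}$. Proposition
\ref{p1} below shows that, for $v=0$,
\begin{equation}\label{free}
\la u,\Xi u\ra=\la u,\Pi_1u\ra-\frac1{2\pi}\sum_j(1-\T_j)\,
\la\ell u,|\partial|^{-1}\ell u\ra .
\end{equation}
We call $\Pi_0$ this operator in the case of the cut wire, where all $\T_j=0$. At
fixed $\omega\ne0$ one has, as limits along $V_\delta$,
\begin{equation}\label{step}
\la\ell_\omega,V_0\ra=1,\qquad\Pi_1V_0=\frac{N\ell_\omega}{2\pi|\omega|},\qquad
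\la V_0,\Pi_1V_0\ra=\frac N{2\pi|\omega|},
\end{equation}
the second limit being in $L^2(dx)$. Hence $\Pi_0V_0=0$ and
$\la V_0,\Pi_0V_0\ra=0$, and the Schwarz inequality gives $\Pi_0\ge0$. We also
recover the Landauer formula $G_\beta(\omega)=\sum_j\T_j$.

\subsection{The interacting case}

\begin{theorem}\label{th}
Suppose either that $v$ is repulsive and $\T_j<1$ for all $j$, or that $v$ is
attractive and $\T_j>0$ for all $j$. Then the limits (\ref{W}) and (\ref{G}) exist
and do not depend on the choice of the cutoffs. Moreover
\begin{align}
\lim_{\omega\to0^+}\ \sup_\beta\ |G_\beta(\omega)|&=0&&\text{in the repulsive case,}\label{rep}\\
\lim_{\omega\to0^+}\ \sup_\beta\ |G_\beta(\omega)-NK|&=0&&\text{in the attractive case,}\label{att}
\end{align}
where the supremum is over all $\beta$ for which $\omega$ is a Matsubara frequency.
\end{theorem}

The theorem is proved in \S\ref{s3}, on the basis of the analysis of \S\ref{s2}.

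\medskip
\noindent{\bf Remarks.}
\begin{enumerate}
\item The clean wire has conductance $NK(\omega)$ and the cut wire has conductance
zero, so the conditions on the $\T_j$ cannot be dropped. No smallness condition
is imposed. In particular the threshold is $K=1$ for every barrier, and no
intermediate value of the conductance occurs on either side of it.

\item The convergence is uniform in $\beta$. It covers both the limit
$\beta\to\infty$ followed by $\omega\to0$ and the limit $\beta\to\infty$ along
$\omega=2\pi/\beta$.

\item For $N=2$ the bulk is the spinning Luttinger model. It lacks the backward
interaction of the Hubbard chain studied in \cite{BFM}. Lattice models are not
covered by our proof.

\item For $N=1$, \cite{KF} also predicts the rates $\omega^{2/K-2}$ in (\ref{rep})
and $\omega^{2K-2}$ in (\ref{att}). We do not prove these exponents, nor do we
study the limit of zero real frequency at fixed positive temperature.
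\end{enumerate}

\section{Analysis of the Barrier}\label{s2}

\subsection{The fermion determinant}\label{s21}

The antiperiodic functions of $\tau$ have the basis $e^{ik\tau}$,
$k\in\frac{2\pi}\beta(\Z+\frac12)$. Let $P_\pm$ be the projections on $\pm k>0$, let
$\mathcal H_\pm$ be their ranges, and put $\Sigma=P_+-P_-$. For a periodic function
$b$, $T(b)=P_+bP_+$ is the Toeplitz operator on $\mathcal H_+$. Given
$0\le\kappa<1$ and a smooth periodic function $\theta$, we define
\begin{equation}\label{Delta}
\Delta_\kappa(\theta)=\det\big[1-\kappa+\kappa\,T(e^{i\theta})T(e^{-i\theta})\big]
=\det\big[1-\kappa\,P_+e^{i\theta}P_-e^{-i\theta}P_+\big].
\end{equation}
Expanding in $\theta$, we get
\begin{equation}\label{second}
\log\Delta_\kappa(\theta)=-\frac\kappa{4\pi}\la\theta,|\partial|\theta\ra+O(\theta^3).
\end{equation}

\begin{proposition}\label{p1}
For every complex $u\in\mathcal U$,
\begin{align}
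Z[u]&=e^{\frac12\la u,\Pi_0u\ra}\prod_j\Delta_{\T_j}(i\partial^{-1}\ell u)
&&\text{if all }\T_j<1,\label{Z0}\\
Z[u]&=e^{\frac12\la u,\Pi_1u\ra}\prod_j\Delta_{1-\T_j}(|\partial|^{-1}\ell u)
&&\text{if all }\T_j>0.\label{Z1}
\end{align}
\end{proposition}

The argument of $\Delta$ is real in (\ref{Z0}) when $u$ is imaginary, and in
(\ref{Z1}) when $u$ is real. These are precisely the two cases needed in
(\ref{W}).

\subsection{Proof of Proposition \ref{p1}}\label{s22}

We may take $N=1$. Both sides are entire in $u$, so we may also suppose $u$ small.

\medskip\noindent{\it 1) Unfolding.} We join each incoming half line to an outgoing
one, and use a coordinate $y$ which is negative on the first and positive on the
second. This gives two channels with Hamiltonian $-i\partial_y$, coupled by
$\Psi(0^+)=S\Psi(0^-)$ with $S\in U(2)$, in a diagonal potential
$A={\rm diag}(A_1,A_2)$. There are two ways to do so. With
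$\kappa=|S_{12}|^2$, they give
\begin{equation}\label{unf}
\begin{aligned}
&A={\rm diag}\big(u(-|y|,\tau),\,u(|y|,\tau)\big),&&\kappa=\T,\\
&A={\rm diag}\big(u(-y,\tau),\,u(y,\tau)\big),&&\kappa=1-\T .
\end{aligned}
\end{equation}
The case $S=1$ is the cut wire in the first line and the clean wire in the second.
Replacing $\Psi$ by $S^{-1}\Psi$ for $y>0$ removes the jump. The propagator becomes
$g=D^{-1}$, where $D=\partial_\tau-i\partial_y$, and the potential becomes
$A_-+A_+$, where $A_-=A\,1_{y<0}$ and $A_+=S^{-1}AS\,1_{y>0}$. We call $Z_S$ the
corresponding value of (\ref{Z}).

At a nonzero frequency $k$, the kernel of $D^{-1}$ is $-ie^{ky}1_{y<0}$ if $k>0$ and
$ie^{ky}1_{y>0}$ if $k<0$. Hence the equation $D\chi=A$ has a diagonal, bounded,
Lipschitz, periodic solution. Its value at $y=0$ is, up to a constant,
$\alpha+\gamma$, where
\begin{equation}\label{ag}
\alpha=i\sum_{\omega<0}e^{i\omega\tau}\int_{-\infty}^0\!dy\,e^{-|\omega y|}A_\omega(y),\qquad
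\gamma=-i\sum_{\omega>0}e^{i\omega\tau}\int_0^\infty\!dy\,e^{-|\omega y|}A_\omega(y).
\end{equation}
Define $\theta$ by $i\theta=(\alpha+\gamma)_1-(\alpha+\gamma)_2$. The two lines of
(\ref{unf}) give $\theta=i\partial^{-1}\ell u$ and $\theta=|\partial|^{-1}\ell u$,
respectively.

\medskip\noindent{\it 2) The Ward identity.} Let $S=1$. By gauge invariance,
$(D-tA)^{-1}=e^{t\chi}ge^{-t\chi}$ and $gAg=[\chi,g]$. Therefore
\[
\partial_t\log{\det}_3(1-tgA)=-\Tr\big[(e^{t\chi}ge^{-t\chi}-g-t[\chi,g])A\big].
\]
The kernel in parentheses is $(e^{t\zeta}-1-t\zeta)\,g({\bf y}-{\bf y}')$, where
${\bf y}=(y,\tau)$ and $\zeta=\chi({\bf y})-\chi({\bf y}')$. Since
$g({\bf y})=O(|{\bf y}|^{-1})$, this kernel is continuous and vanishes on the
diagonal. Hence the trace is zero, and $\log Z_1$ is quadratic in $u$.

\medskip\noindent{\it 3) The loops that cross the barrier.} The loops with all
vertices on the same side of $y=0$ do not depend on $S$. The other loops converge
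absolutely, because $1_{y<0}\,g\,1_{y>0}$ and $1_{y>0}\,g\,1_{y<0}$ have singular
values $1/(2|k|)$ and so are Hilbert--Schmidt. Put $t_\pm=A_\pm(1-gA_\pm)^{-1}$. The
identity
\[
1-gA_--gA_+=(1-gA_-)(1-gt_-gt_+)(1-gA_+)
\]
shows that these loops sum to $\log\det(1-t_-gt_+g)$, the determinant being taken
on the functions supported in $y<0$.

For $f\in\mathcal H_+$, let $E_-f$ be the solution of $D\Psi=0$ in $y<0$ with boundary
value $f$, which is obtained by multiplying the mode $k$ by $e^{ky}$. Define $E_+f$
in $y>0$ in the same way for $f\in\mathcal H_-$. If $\phi$ is supported in $y>0$,
then $(g\phi)|_{y=0}\in\mathcal H_+$ and $g\phi=E_-(g\phi)|_{y=0}$ in $y<0$. The
symmetric statement holds too. By cyclicity,
\[
\det(1-t_-gt_+g)={\det}_{\mathcal H_+}(1-X_+X_-),\qquad X_\pm f=(gt_\pm E_\pm f)|_{y=0}.
\]

Let $f\in\mathcal H_+$. The function $\Psi=E_-f+gt_-E_-f$ is a square integrable
solution of $(D-A)\Psi=0$ in $y<0$. Hence $e^{-\chi}\Psi$ is a free solution, and the
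boundary value $f+X_-f$ belongs to $e^{\alpha}\mathcal H_+$. Its projection on
$\mathcal H_+$ is $f$, so that
\[
f+X_-f=e^\alpha T(e^{-\alpha})f .
\]
We have used the rule $T(b_1b_2)=T(b_1)T(b_2)$, which is valid if $b_1$ has no
positive frequencies or $b_2$ has no negative ones. In the same way,
$f'+X_+f'\in S^{-1}e^\gamma\mathcal H_-$ for $f'\in\mathcal H_-$, that is
$P_+e^{-\gamma}Sf'=-T(e^{-\gamma})SX_+f'$. Taking $f'=X_-f$, we get
\[
T(e^{-\gamma})S\,(1-X_+X_-)f=P_+e^{-\gamma}S(f+X_-f)=T(e^{-\gamma}Se^\alpha)T(e^{-\alpha})f .
\]
Thus $1-X_+X_-=S^{-1}M$, where $M$ is the $2\times2$ block operator with entries
$S_{ab}M_{ab}$ and
\[
M_{ab}=T(e^{\gamma_a})\,T(e^{\alpha_b})\,T(e^{\gamma_a})^{-1}\,T(e^{\alpha_b})^{-1}.
\]
Since the symbols are smooth, each $M_{ab}-1$ is of trace class.

\medskip\noindent{\it 4) Conclusion.} For $S\in U(2)$ one has
$S_{11}S_{22}/\det S=1-\kappa$ and $S_{12}S_{21}/\det S=-\kappa$. The Schur complement
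formula then gives
\[
\frac{Z_S}{Z_1}=\frac{\det(S^{-1}M)}{\det M_{11}\det M_{22}}
=\det\big[1-\kappa+\kappa\,M_{22}^{-1}M_{21}M_{11}^{-1}M_{12}\big].
\]
Put $F=T(e^{\alpha_1-\alpha_2})$ and $F'=T(e^{\gamma_1-\gamma_2})$. The operators
$T(e^{\alpha_b})$ commute with each other, and so do the $T(e^{\gamma_a})$. It follows
that $M_{22}^{-1}M_{21}M_{11}^{-1}M_{12}$ is conjugated, by
$T(e^{\alpha_2})T(e^{\gamma_2})$, to
\[
FF'F^{-1}F'^{-1}=T(e^{i\theta})T(e^{-i\theta}).
\]
Hence $Z_S=Z_1\Delta_\kappa(\theta)$. For the clean wire, step 2 and (\ref{Pi1}) give
$Z_1=e^{\frac12\la u,\Pi_1u\ra}$, which proves (\ref{Z1}). Its second order term is
(\ref{free}), by (\ref{second}). For the cut wire, $Z_1$ is again the exponential of
a quadratic form. Comparing the second order terms of the two representations at
any $\T\in(0,1)$, we find that this form is $\frac12\la u,\Pi_0u\ra$. This proves
(\ref{Z0}). \qed

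\subsection{The effective action of the barrier}\label{s23}

From now on $\theta$ is real and belongs to the Sobolev space $H^1$ of the circle,
and $U$ is the operator of multiplication by $e^{i\theta}$. The map
$\theta\mapsto P_+UP_-$ is smooth from $H^1$ to the Hilbert--Schmidt class, and its
values are contractions. Hence $\Delta_\kappa$ is smooth on $H^1$ and
$0<\Delta_\kappa\le1$. We write
\begin{equation}\label{s}
\kappa=\frac{4s^2}{(1+s^2)^2},\qquad0\le s<1 .
\end{equation}
In App.~\ref{appA} we show that, for smooth $\theta$,
\begin{equation}\label{sform}
\Delta_\kappa(\theta)=\det\frac{1+s^2\Sigma\Sigma'}{1+s^2},\qquad\Sigma'=U\Sigma U^* .
\end{equation}
We denote by $\partial_f$ the derivative with respect to $\theta$ in the direction
$f$, and we introduce the unitary operators
\begin{equation}\label{words}
W_m=(U\Sigma U^*\Sigma)^m\,U,\qquad m\ge0 .
\end{equation}

\begin{lemma}\label{l1}
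Let $f\in H^1$ be real and put $\dot\Sigma=i[f,\Sigma]$. Then
\begin{equation}\label{hess}
-\partial_f^2\log\Delta_\kappa=s^2\,\Tr\big(\dot\Sigma B\dot\Sigma B^*\big),\qquad
B=\sum_{m\ge0}(-s^2)^mW_m .
\end{equation}
In particular, uniformly in $\theta$ and $\beta$,
\begin{equation}\label{hessb}
|\partial_f^2\log\Delta_\kappa|\le\frac{2s^2}{\pi(1-s^2)^2}\,\la f,|\partial|f\ra .
\end{equation}
\end{lemma}

\proof By continuity we may take $\theta$ and $f$ smooth. Let $\Phi(t,t')$ be minus
the logarithm of the r.h.s.\ of (\ref{sform}), with $\Sigma$ replaced by
$e^{itf}\Sigma e^{-itf}$ and $\Sigma'$ replaced by $e^{it'f}\Sigma'e^{-it'f}$. By
unitary invariance, $\Phi$ depends only on $t'-t$. Hence the l.h.s.\ of (\ref{hess})
equals $-\partial_t\partial_{t'}\Phi(0,0)$. Put $Y=(1+s^2\Sigma\Sigma')^{-1}$ and
$\dot\Sigma'=U\dot\Sigma U^*$. Then $\partial_{t'}\Phi=-s^2\Tr(Y\Sigma\dot\Sigma')$ and
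\[
-\partial_t\partial_{t'}\Phi=s^2\,\Tr\big[Y\dot\Sigma\,(1-s^2\Sigma'Y\Sigma)\,\dot\Sigma'\big]
=s^2\,\Tr\big[Y\dot\Sigma Y^*\dot\Sigma'\big].
\]
This is (\ref{hess}) with $B=Y^*U$, and the series for $B$ is the Neumann series.
Finally, $\|B\|\le(1-s^2)^{-1}$ and
$\Tr\,\dot\Sigma^2=\frac2\pi\la f,|\partial|f\ra$. \qed

The gradient of $\log\Delta_\kappa$ vanishes at $\theta=0$, so by (\ref{hessb}) it
grows at most linearly. This justifies the differentiations under Gaussian
integrals and the integrations by parts that follow.

\subsection{The integration of the bulk}\label{s24}

We define
\begin{equation}\label{z}
\begin{aligned}
&\kappa_j=\T_j,&&z(\omega)=\big(K(\omega)^{-1}-1\big)/N&&\text{in the repulsive case,}\\
&\kappa_j=1-\T_j,&&z(\omega)=\big(K(\omega)-1\big)/N&&\text{in the attractive case.}
\end{aligned}
\end{equation}
Under the hypotheses of Theorem \ref{th}, all $\kappa_j<1$ and $z\ge0$. Moreover,
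since $K\ne1$, there are $z_0,\omega_0>0$ such that
\begin{equation}\label{z0}
z(\omega)\ge z_0\qquad\text{for }0<|\omega|\le\omega_0 .
\end{equation}
Let $\E_0$ be the expectation over the real centered Gaussian field $\theta$, with no
zero mode, whose covariance $c$ has the symbol $2\pi z(\omega)/|\omega|$. We put
\begin{equation}\label{meas}
\Delta=\prod_j\Delta_{\kappa_j}=e^{-\cS},\qquad\E F=\frac{\E_0(F\Delta)}{\E_0\Delta},
\end{equation}
so that $\E$ is the expectation in a translation invariant probability measure. Its
{\it stiffness} is
\begin{equation}\label{Ups}
\Upsilon_\beta(\omega)=-\frac{4\pi}{\beta\omega}\,\partial_\varepsilon^2
\log\E_0\Delta(\theta+\varepsilon\cos\omega\tau)\Big|_{\varepsilon=0}.
\end{equation}

\begin{proposition}\label{p2}
The limits (\ref{W}) and (\ref{G}) exist and do not depend on the cutoffs. One has
$G_\beta(\omega)=\Upsilon_\beta(\omega)$ in the repulsive case and
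$G_\beta(\omega)=NK(\omega)-K(\omega)^2\,\Upsilon_\beta(\omega)$ in the attractive case.
\end{proposition}

\proof Let $(\Pi,\Theta)=(\Pi_0,-\partial^{-1}\ell)$ in the repulsive case and
$(\Pi,\Theta)=(\Pi_1,|\partial|^{-1}\ell)$ in the attractive one. By Proposition
\ref{p1},
\[
Z[\iota(a+u)]=e^{\frac12\iota^2\la a+u,\Pi(a+u)\ra}\,\Delta\big(\Theta(a+u)\big).
\]
We absorb the exponential into the Gaussian measure. The covariance of $a$ becomes
\[
\Gamma_n=|v|^{1/2}Q_n\big(1-\iota^2Q_n|v|^{1/2}\Pi|v|^{1/2}Q_n\big)^{-1}Q_n|v|^{1/2},
\]
and its mean becomes $\iota^2\Gamma_n\Pi u$. The inverse is bounded uniformly in $n$,
because $\Pi_0\ge0$ and, in the attractive case, $N\max|\hat v|<\pi$. It converges
strongly as $n\to\infty$. We call $\Gamma$ the strong limit of $\Gamma_n$, which is
obtained by setting $Q_n=1$.

Since $\hat\ell_\omega(p)=-2i|\omega|p/(p^2+\omega^2)$, we have
$\la\ell_\omega,|v|\ell_\omega\ra=O(\omega^{-2})$. Hence $\Theta|v|^{1/2}$ is
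Hilbert--Schmidt from $L^2$ to $H^1$, and the covariance of $\Theta a$ converges in
trace norm on $H^1$. As $\Delta$ is bounded and continuous, the limit (\ref{W})
exists and
\begin{equation}\label{Wlim}
e^{\mathcal W(u)}=e^{\frac12\iota^2\la u,(\Pi+\iota^2\Pi\Gamma\Pi)u\ra}\,
\frac{\E_0\Delta(\theta+f_u)}{\E_0\Delta(\theta)},\qquad f_u=\Theta(1+\iota^2\Gamma\Pi)u,
\end{equation}
provided that $\Theta\Gamma\Theta^*=c$.

To check this, let $\Gamma_1$ be the multiplier $\hat v/(1+\hat v\Pi_1)$. At fixed
$\omega\ne0$,
\[
\frac N{2\pi|\omega|}\la\ell_\omega,\Gamma_1\ell_\omega\ra
=\frac{|\omega|}\pi\int dp\,\Big[\frac1{\omega^2+p^2}
-\frac1{\omega^2+p^2(1+N\hat v(p)/\pi)}\Big]=1-K(\omega).
\]
In the attractive case $\Gamma=-\Gamma_1$. In the repulsive case $\Pi_1-\Pi_0$ has rank
one, and the resolvent formula gives
$\la\ell_\omega,\Gamma\ell_\omega\ra=\la\ell_\omega,\Gamma_1\ell_\omega\ra/K(\omega)$.
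In both cases $\la\ell_\omega,\Gamma\ell_\omega\ra=2\pi|\omega|z(\omega)$, as required.

Now take $u=u_\delta$ and use (\ref{step}). In the repulsive case the quadratic form
in (\ref{Wlim}) tends to zero. The function $f_u$ is a multiple of $\sin\omega\tau$ and
tends to $-\omega^{-1}\sin\omega\tau$. In the attractive case $f_u$ is a multiple of
$\cos\omega\tau$ and tends to $K(\omega)\omega^{-1}\cos\omega\tau$, while
\[
\la u,(\Pi_1+\Pi_1\Gamma\Pi_1)u\ra\to\frac\beta2\,\frac{NK(\omega)}{2\pi\omega}.
\]
The claim follows from (\ref{G}), (\ref{Ups}) and translation invariance. \qed

It remains to show that the stiffness vanishes at low frequency. The lower bound is
given by the following lemma, proved in App.~\ref{appB}.

\begin{lemma}\label{l2}
$\Upsilon_\beta(\omega)\ge0$.
\end{lemma}

\subsection{The infrared analysis}\label{s25}

Fix a smooth even function $\varphi$ with $0\le\varphi\le1$, equal to $1$ on $[-1,1]$
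and vanishing outside $[-2,2]$. Let $L_\lambda$ be the Fourier multiplier
$\varphi(\cdot/\lambda)$. For a periodic or antiperiodic function $w(\tau)$, which may
depend on $\theta$, we put
\[
\|w\|_q=\Big(\E\,\frac1\beta\int_0^\beta d\tau\,|w(\tau)|^q\Big)^{1/q}.
\]
For $1<q<\infty$, the operators $U$, $L_\lambda$ and $\Sigma$ are bounded in this norm,
uniformly in $\beta$ and $\lambda$. For $\Sigma$, which we extend to periodic functions
as the multiplier ${\rm sgn}(\omega)$, this is the theorem of M.~Riesz.

We call {\it odd word of order $m$} the operator $W_m$, or the one obtained from it by
exchanging $U$ and $U^*$. It contains $2m+1$ letters $U$ or $U^*$, and it is multiplied
by $e^{\pm i\zeta}$ when a constant $\zeta$ is added to $\theta$. We define
\begin{equation}\label{am}
a_m(\lambda)=\sup\|L_\lambda WL_\lambda w\|_2 ,
\end{equation}
where the supremum is over the two odd words $W$ of order $m$, over
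$\beta\ge\pi/\lambda$, and over the antiperiodic $\theta$-dependent functions $w$ with
$\|w\|_4\le1$. Clearly $a_m\le1$.

\begin{lemma}\label{l3}
For every $m\ge0$, $\ \lim_{\lambda\to0}a_m(\lambda)=0$.
\end{lemma}

The proof introduces an intermediate scale $\mu\le\omega_0$ and splits
\[
\Sigma=\Sigma^>+\Sigma^<,\qquad\Sigma^>=\Sigma(1-L_\mu),\qquad\Sigma^<=\Sigma L_\mu .
\]
Let $W^>$ be the word $W$ with every $\Sigma$ replaced by $\Sigma^>$. On slowly varying
functions, $W^>$ acts approximately as multiplication by the periodic random function
\begin{equation}\label{b}
b=L_\mu W^>1 .
\end{equation}
We first show that $b$ has no long range order. Here and in \S\ref{s26}, $C$ denotes
constants which may depend on $m$, $z_0$ and the $\kappa_j$, but not on $\beta$,
$\lambda$ or $\mu$.

\begin{lemma}\label{l4}
If $d(\tau)$ is the distance from $\tau$ to $\beta\Z$, then
\begin{equation}\label{MW}
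\big|\E\,b(\tau)\overline{b(0)}\big|\le C\,\big[\log(2+\mu\,d(\tau))\big]^{-1/2}.
\end{equation}
\end{lemma}

\proof We take $W=W_m$, the other word being treated in the same way. The function
$b$ is smooth and stationary, so $\E|b(\tau)|^q=\|b\|_q^q\le C$ for every $\tau$ and for
$q=2,4,8$.

Let $h=e^{i\omega\tau}$, with $0<|\omega|\le\mu$. The derivative $\partial_hb$ is a sum of
$2m+1$ terms, in each of which $ih$ is inserted next to a letter $U$, or $-ih$ next to
a letter $U^*$. We move $h$ to the left of all the operators. This translates by
$\omega$ the symbols of the multipliers $\Sigma^>$ and $L_\mu$ that it crosses. These
symbols have derivatives bounded by $C/\mu$, and the signs $\pm$ add up to one. Hence
\begin{equation}\label{var}
\partial_hb=h\,(ib+r_\omega),\qquad\E|r_\omega(\tau)|^2=\|r_\omega\|_2^2\le C\omega^2/\mu^2,
\end{equation}
where we have used that $r_\omega$ is also smooth and stationary.

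Next let $h=\sum_{0<|\omega|\le\mu}h_\omega e^{i\omega\tau}$ be real, and put
$\xi_h=\la\theta,c^{-1}h\ra+\partial_h\cS$. Gaussian integration by parts gives
$\E\,\partial_hF=\E(F\xi_h)$. Applying this to $F=\xi_h$, and using (\ref{z0}) and
(\ref{hessb}), we get
\begin{equation}\label{fisher}
\E\,\xi_h^2=\la h,c^{-1}h\ra+\E\,\partial_h^2\cS\le C\la h,|\partial|h\ra .
\end{equation}
Now take $F=b(\tau)\overline{b(0)}$. By (\ref{var}), (\ref{fisher}) and the Schwarz
inequality,
\begin{equation}\label{bog}
|h(\tau)-h(0)|\,|\E F|\le C\la h,|\partial|h\ra^{1/2}+\frac C\mu\sum_\omega|\omega h_\omega| .
\end{equation}
We may suppose $\mu d(\tau)$ large, and we choose
\[
h(t)=\sum_{n=n_0}^{n_1}\frac1n\cos\frac{2\pi nt}\beta,\qquad
n_0=\Big\lceil\frac\beta{d(\tau)}\Big\rceil,\quad n_1=\Big\lfloor\frac{\beta\mu}{2\pi}\Big\rfloor .
\]
Then $h(0)\ge\log(\mu d(\tau))-C$, while summation by parts gives $|h(\tau)|\le1$.
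Moreover $\la h,|\partial|h\ra=\pi h(0)$ and $\sum|\omega h_\omega|\le\mu$. Inserting
these estimates in (\ref{bog}) proves (\ref{MW}). \qed

\subsection{Proof of Lemma \ref{l3}}\label{s26}

Let $W$ be an odd word of order $m$. Suppose that $8\lambda\le\mu\le\omega_0$,
$\beta\ge\pi/\lambda$ and $\|w\|_4\le1$. We put $\tilde w=L_\lambda w$ and write
\begin{equation}\label{three}
L_\lambda W\tilde w=L_\lambda(W-W^>)\tilde w+L_\lambda\big(W^>\tilde w-\tilde w\,W^>1\big)
+L_\lambda\big(\tilde w\,W^>1\big).
\end{equation}

\noindent{\it 1) The first term.} In $W^>$ we substitute $\Sigma^>=\Sigma-\Sigma^<$ and
expand. Then $W-W^>$ is a sum of at most $4^m$ terms. Each term is, up to a sign, a
product of at least two blocks separated by factors $\Sigma^<$, and the blocks contain
only the letters $U$, $U^*$ and the full operator $\Sigma$. The total number of letters
is odd, so one of the blocks is an odd word of order $m'<m$.

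This block has a factor $\Sigma^<$ or $L_\lambda$ on each side. These factors are not
changed by multiplication with $L_{2\mu}$, so we may insert $L_{2\mu}$ on both sides of
the block. The operators to its right are bounded in $\|\cdot\|_4$, and those to its
left are bounded in $\|\cdot\|_2$. Since the function $w$ in (\ref{am}) is allowed to
depend on $\theta$, we obtain
\begin{equation}\label{t1}
\|L_\lambda(W-W^>)\tilde w\|_2\le C\max_{m'<m}a_{m'}(2\mu).
\end{equation}
For $m=0$ this term is absent.

\medskip\noindent{\it 2) The second term.} On both periodic and antiperiodic functions,
$\Sigma^>$ is the convolution on $\R$ with a principal value kernel $J_\mu(t)$. The
derivative of its symbol is smooth and compactly supported, so
$\int dt\,|tJ_\mu(t)|\le C/\mu$. Moreover
$\|\tilde w(\cdot-t)-\tilde w\|_4\le C\lambda|t|$. By the H\"older inequality, for any
periodic $F$,
\[
\|[\Sigma^>,\tilde w]F\|_2\le\int dt\,|J_\mu(t)|\,\|\tilde w(\cdot-t)-\tilde w\|_4\,\|F\|_4
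\le C\,\frac\lambda\mu\,\|F\|_4 .
\]
Commuting $\tilde w$ through the $2m$ factors $\Sigma^>$, we get
\begin{equation}\label{t2}
\|W^>\tilde w-\tilde w\,W^>1\|_2\le C\lambda/\mu .
\end{equation}

\noindent{\it 3) The third term.} Only the frequencies of $W^>1$ of size at most
$4\lambda$ contribute, so this term equals $L_\lambda(\tilde w\,L_{4\lambda}b)$. By the
H\"older inequality,
\[
\|L_\lambda(\tilde w\,L_{4\lambda}b)\|_2\le C\|L_{4\lambda}b\|_4
\le C\|L_{4\lambda}b\|_2^{1/3}\,\|b\|_8^{2/3}.
\]
The quantity $\|L_{4\lambda}b\|_2^2$ is the integral over $\R$ of
$\E\,b(\tau)\overline{b(0)}$ against the kernel of $L_{4\lambda}^2$. This kernel is bounded
by $C\lambda(1+\lambda|\tau|)^{-2}$. Since $\beta\ge\pi/\lambda$, the region
$d(\tau)\le(\lambda\mu)^{-1/2}$ contributes at most $C(\lambda/\mu)^{1/2}$. In the
complementary region we use (\ref{MW}). It follows that
$\|L_{4\lambda}b\|_2^2\le C[\log(\mu/\lambda)]^{-1/2}$.

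\medskip
Collecting the three bounds, we find
\begin{equation}\label{rec}
a_m(\lambda)\le C\Big[\max_{m'<m}a_{m'}(2\mu)+\frac\lambda\mu
+\Big(\log\frac\mu\lambda\Big)^{-1/12}\Big].
\end{equation}
We let $\lambda\to0$ and then $\mu\to0$. The lemma follows by induction on $m$. \qed

\section{Proof of Theorem \ref{th}}\label{s3}

The existence of the limits is contained in Proposition \ref{p2}. Let
$f=\cos\omega\tau$. By (\ref{Ups}) and Lemma \ref{l2},
\begin{equation}\label{up}
0\le\Upsilon_\beta(\omega)=\frac{4\pi}{\beta\omega}
\Big[\E\,\partial_f^2\cS-{\rm Var}(\partial_f\cS)\Big]
\le\frac{4\pi}{\beta\omega}\,\E\,\partial_f^2\cS .
\end{equation}
The operator $\dot\Sigma=i[f,\Sigma]$ has norm at most $2$. It connects only frequencies
$k$ and $k\pm\omega$ of opposite sign. Hence $\dot\Sigma=\mathcal P\dot\Sigma\mathcal P$,
where $\mathcal P$ is the projection on the $\beta\omega/\pi$ modes with $|k|<\omega$. For
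each species, it follows that
\[
\E\,\big|\Tr(\dot\Sigma B\dot\Sigma B^*)\big|\le4\,\E\,\|\mathcal PB\mathcal P\|_{HS}^2
\le4\sum_{|k|<\omega}\|L_\omega BL_\omega e^{ik\tau}\|_2^2 .
\]
Let $s_j<1$ correspond to $\kappa_j$ through (\ref{s}). By Lemma \ref{l1} and the
definition (\ref{am}), which applies since $\beta\ge2\pi/\omega$,
\begin{equation}\label{final}
0\le\Upsilon_\beta(\omega)\le16\sum_{j=1}^Ns_j^2\Big(\sum_{m\ge0}s_j^{2m}a_m(\omega)\Big)^2 .
\end{equation}
The r.h.s.\ does not depend on $\beta$. Since $a_m\le1$, Lemma \ref{l3} and dominated
convergence show that it tends to zero as $\omega\to0$. Proposition \ref{p2} and
(\ref{K}) now give (\ref{rep}) and (\ref{att}). \qed

\appendix

\section{Proof of (\ref{sform})}\label{appA}

Let $P=P_+$ and $P'=UPU^*$. For smooth $\theta$, $P-P'$ is of trace class, and
$\Delta_\kappa$ is the determinant of $1-\kappa+\kappa PP'P$ on the range of $P$. By the
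structure theorem for two projections \cite{Ha}, the Hilbert space is the orthogonal
sum of the following invariant subspaces.

\begin{enumerate}
\item The subspace where $P=P'$. It contributes a factor $1$ to both sides of
(\ref{sform}).

\item Planes in which $P$ and $P'$ project on two lines forming an angle $\phi$. In
such a plane $\Sigma\Sigma'$ has eigenvalues $e^{\pm2i\phi}$, and both sides receive the
factor
\[
\frac{|1+s^2e^{2i\phi}|^2}{(1+s^2)^2}=1-\kappa\sin^2\phi .
\]

\item The subspaces ${\rm Ran}P\cap\ker P'$ and $\ker P\cap{\rm Ran}P'$, on which
$\Sigma\Sigma'=-1$. They have the same finite dimension $n$, because $T(e^{i\theta})$ has
index zero. Together they contribute
$[(1-s^2)/(1+s^2)]^{2n}=(1-\kappa)^n$ to both sides. \qed
\end{enumerate}

\section{Proof of Lemma \ref{l2}}\label{appB}

We shall show that, on smooth $\theta$, $\Delta_\kappa$ is a pointwise limit of convex
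combinations of characters $e^{i\Lambda(\theta)}$, with $\Lambda$ real and linear. The same
is then true for the product $\Delta$. Since $\E_0e^{i\Lambda(\theta)}>0$, every such
combination $F$ satisfies $|\E_0F(\theta+f)|\le\E_0F(\theta)$. By dominated convergence,
\[
\E_0\Delta(\theta+f)\le\E_0\Delta(\theta)
\]
for smooth $f$. This holds first when $\theta$ is truncated to finitely many modes, and
then in general by the continuity of $\Delta$ on $H^1$. By (\ref{Ups}), it implies the
lemma.

Let $n$ be even and let $\mathcal K_n$ be the span of the $n$ modes with
$|k|<\pi n/\beta$. Sampling at the points $\tau_l=l\beta/n$, or at the points
$\tau_l'=\tau_l+\beta/(2n)$, defines after normalization two unitary maps
$I,I':\mathcal K_n\to\mathbb C^n$. The matrix $O=I(i\Sigma)I'^*$ is real and orthogonal,
because $i\Sigma$ preserves real functions. Let $\mathsf U$ and $\mathsf U'$ be the
diagonal matrices with entries $e^{i\theta(\tau_l)}$ and $e^{i\theta(\tau'_l)}$. By the
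Cauchy--Binet formula,
\begin{equation}\label{CB}
\det(1+s^2O\mathsf U'O^T\mathsf U^*)=\sum_{|\mathcal A|=|\mathcal B|}s^{2|\mathcal A|}
(\det O_{\mathcal A\mathcal B})^2\prod_{l\in\mathcal A}e^{-i\theta(\tau_l)}
\prod_{l\in\mathcal B}e^{i\theta(\tau'_l)} .
\end{equation}
At $\theta=0$ this equals $(1+s^2)^n$. Dividing by this number, we obtain a convex
combination of characters, which can be written as
\begin{equation}\label{Fn}
F_n(\theta)=\det\Big[1+\frac{s^2}{1+s^2}\,(\Sigma U_n'\Sigma-U_n)\,U_n^*\Big],\qquad
U_n=I^*\mathsf UI,\quad U_n'=I'^*\mathsf U'I' .
\end{equation}

Expand $e^{i\theta}$ in Fourier series and consider a term $e^{i\omega\tau}$ with
$|\omega|<\pi n/\beta$. In both $U_n$ and $U'_n$ it shifts $k$ to $k+\omega$, modulo
$2\pi n/\beta$. When the shift wraps around the edge of the band, it carries the sign $+1$
in $U_n$ and $-1$ in $U'_n$. In that case it also reverses the sign of $k$, so it cancels
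in $\Sigma U'_n\Sigma-U_n$. The contribution of the term is therefore exactly
$\Sigma e^{i\omega\tau}\Sigma-e^{i\omega\tau}$. A term with $|\omega|\ge\pi n/\beta$ contributes
an operator of trace norm at most $2n\le2\beta|\omega|/\pi$.

The Fourier coefficients of $e^{i\theta}$ decay rapidly. Hence, extending the operators by
zero outside $\mathcal K_n$, $\Sigma U'_n\Sigma-U_n$ converges to $\Sigma U\Sigma-U$ in trace
norm, while $U_n$ converges strongly to $U$. It follows that $F_n(\theta)$ converges to the
r.h.s.\ of (\ref{sform}). \qed

\end{document}
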